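\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[width=16cm, height=22cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\mass}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ad}{ad}
\newcommand{\defeq}{\stackrel{\mathrm{def}}{=}}

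\title{Positivity of the Supersymmetric Path Integral and the Singularities of Symplectic Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the singularities of compact holomorphic symplectic orbifolds with $h^{2,0}=1$ are bounded in every dimension: the orders of the local groups and the number of components of the singular locus do not exceed a computable function of the dimension. This extends a theorem of Fu and Menet beyond dimension four. We deduce a version of Mukai's bound for finite groups of symplectic automorphisms that holds on every irreducible symplectic manifold. We also show that in dimension $2n$, a symplectic automorphism of prime order $p$ of such a manifold satisfies $p \leq 300(n+1)\log^2(n+1)$, which is optimal up to the constant and the logarithm. The guiding observation is that the supersymmetric path integral of Hanisch and Ludewig has a nonnegative density when the holonomy lies in $\Sp(n)$.
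\end{abstract}

\section{Introduction}

Recently, Engel and Mauri \cite{EM} showed that irreducible symplectic manifolds with $b_2 \geq 5$ fall into finitely many deformation classes in each dimension. They prove the hyperk\"ahler SYZ conjecture (see also \cite{OA}) and then apply the boundedness theorem for Lagrangian fibrations of \cite{EFGMS}.

Much less is known for symplectic \emph{orbifolds}. By these we mean compact K\"ahler orbifolds whose space of holomorphic two-forms is spanned by a nondegenerate form $\sigma$. There are examples with $b_2 = 3$, which carry no Lagrangian fibration, and a first question is whether the singularities can be bounded in terms of the dimension. Fu and Menet \cite{FM} answered it in dimension four, for isolated singularities: there are at most $91$ singular points, and the local groups have bounded order. A closely related question asks for a bound on finite groups of automorphisms preserving $\sigma$. For K3 surfaces, Nikulin \cite{Nik} showed that the elements of such a group have order at most $8$, and Mukai \cite{Muk} that the group has order at most $960$.

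\medskip

In this paper we settle both questions in all dimensions, with no assumption on Betti numbers, on fibrations or on the codimension of the singular locus. The method comes from the supersymmetric path integral.

\paragraph{Positivity of the path integral.} Hanisch and Ludewig \cite{HL} give a meaning to the integral of $e^{-S-\omega}$ over the loop space of a spin manifold. They read $e^{-S}$ as the Wiener measure, and the top degree part of $e^{-\omega}$ as the supertrace of the spinor holonomy of the loop. The result is the index of the Dirac operator, up to normalization, and the integral localizes on the constant loops. Now if the holonomy $u$ lies in $\Sp(n)$ and has eigenvalues $e^{\pm i\theta_j}$, its complex supertrace is
\begin{equation} \label{Positivity}
 \str_\C(u) = \det{}_{\C}(1-u) = \prod_{j=1}^n 4\sin^2(\theta_j/2) \geq 0 .
\end{equation}
On a hyperk\"ahler space $X$, the path integral is therefore a positive measure of total mass $\chi(X,\OO)$.

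The constant loops of an orbifold have several components, called \emph{sectors}: $X$ itself and the fixed loci of the elements of its local groups. By \eqref{Positivity}, one expects each sector to receive a nonnegative share of the total mass, so that no cancellation occurs in Kawasaki's Riemann--Roch formula. We prove this for the localized integral, in which the Wiener measure has become the Gaussian measure on twisted loops in a tangent space; see Prop.~\ref{PropGaussian}. The path integral on the orbifold itself is not needed. For a symplectic orbifold that is not flat, all the shares turn out to be strictly positive.

\paragraph{Boundedness of singularities.} Our main result, Thm.~\ref{ThmMain}, provides a computable constant $C_n$ such that every symplectic orbifold $X$ of complex dimension $2n$ satisfies
\begin{equation} \label{MainIntro}
 |\Gamma_x| \leq C_n \quad \text{for all } x \in X, \qquad \#\{\text{irreducible components of } X_{\mathrm{sing}}\} \leq C_n ,
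\end{equation}
where $\Gamma_x$ is the local group at $x$. The reason is that a large local group contains many elements with a small rotation angle, and their sectors together would carry more mass than is available. The difficulty is that these sectors can have positive dimension, so that their masses involve unknown characteristic numbers. We overcome it by a curvature identity, Prop.~\ref{PropIdentity}. It forces the relevant normal bundles to be flat and makes an induction on the dimension possible.

\paragraph{Applications.} If $X$ is not flat and a finite group $G$ acts faithfully on $X$ preserving $\sigma$, then $|G|$ is bounded by a computable function of $n$; see Thm.~\ref{ThmGroups}. The constants produced by our induction are enormous. For an automorphism of prime order $p$ preserving $\sigma$ on an irreducible symplectic manifold, however, we obtain
\begin{equation} \label{PrimeIntro}
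 p \leq 300\,(n+1)\log^2(n+1);
\end{equation}
see Thm.~\ref{ThmPrime}. Generalized Kummer varieties have symplectic automorphisms of order $n+1$ \cite{BNS}, so at most the constant and the logarithm can be improved.

\medskip

For manifolds with $b_2 \geq 5$, the existence of some bound on $|G|$ already follows from \cite{EM}, since the group of automorphisms acting trivially on $H^2$ is finite and deformation invariant \cite{HT}. This gives no control on the size of the bound. Estimates for $b_2$, such as the conditional linear one in \cite{FWZ}, only restrict the image of $G$ in $\mathrm{GL}(H^2)$, and the Kummer automorphisms just mentioned act trivially on $H^2$. For orbifolds that admit a Lagrangian fibration, qualitative boundedness is the subject of \cite{EFGMS}. We make no claim about finiteness of deformation classes.

Several ingredients have predecessors. The use of the Riemann--Roch formula together with the formula of Hitchin and Sawon \cite{HS} to control singular points goes back to \cite{FM}. The expression of fixed point integrands by stochastic areas is due to Bismut \cite{Bis}. Signs of powers of $\mathrm{SU}(2)$-invariant forms are familiar from Verbitsky's work \cite{Ver}, and curvature inequalities for Segre classes are used in \cite{FWWZ}. Our Lemma~\ref{LemmaWheels} is a twisted form of the consequence of the wheeling theorem \cite{BLT} used in \cite{HS, NW}. The computation in its proof is the one behind the dynamical Yang--Baxter equation in \cite{AM}.

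\medskip

We begin by recalling the curvature of hyperk\"ahler orbifolds and Kawasaki's formula. In \S\ref{SectionMass}, we study the mass of a single sector. The bounds \eqref{MainIntro} are proved in \S\ref{SectionBounded}, and automorphisms are treated in \S\ref{SectionAutomorphisms}.

\tableofcontents

\section{Preliminaries}

This section fixes notation and states the facts about orbifolds that we rely on. All orbifolds are compact and connected, and dimensions are complex. Orbifolds other than sectors are effective.

\subsection{Hyperk\"ahler orbifolds}

Let $X$ be a symplectic orbifold of dimension $2n$. Every K\"ahler class contains a unique Ricci-flat metric, and all holomorphic forms are parallel for it \cite{Cam}. After rescaling $\sigma$, this metric is hyperk\"ahler, with complex structures $I, J, IJ$ and holomorphic symplectic form $\sigma$. We fix such a metric. Since holomorphic forms are parallel, any hyperk\"ahler orbifold of dimension $2n$ satisfies
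\begin{equation} \label{TotalBound}
 \chi(X,\OO) \leq 4^n .
\end{equation}

\paragraph{Curvature.} The curvature tensor of a hyperk\"ahler orbifold satisfies
\begin{equation} \label{Invariance}
 R(Iu,Iv) = R(Ju,Jv) = R(u,v),
\end{equation}
and the tensor $\Omega(u,v,w,z) = R(u,Jv,w,Jz)$ on $T^{1,0}X$ is totally symmetric \cite{HS}. If $W$ is a quaternionic subspace of a tangent space and $(e_u)$ is a unitary basis of $W^{1,0}$, then
\begin{equation} \label{PartialTrace}
 \sum_u R(e_u,\bar e_u) = 0 .
\end{equation}
Indeed, $(J\bar e_u)$ is another unitary basis, and by \eqref{Invariance}, passing to it changes the sign of the sum. As $J$ is parallel, \eqref{PartialTrace} also holds for the covariant derivatives of $R$.

\paragraph{The theta class.} Let $\Theta_X$ be the $(0,2)$-form obtained by contracting the two holomorphic indices of $\tr(R\wedge R)$ with $\sigma^{-1}$. It is $\bar\partial$-closed, and it is the Rozansky--Witten form of the theta graph. Up to a universal constant, $\Theta_X(Ju,Jv)$ is the complete contraction of $\Omega(u,\cdot,\cdot,\cdot)$ with $\Omega(v,\cdot,\cdot,\cdot)$ by means of $\sigma^{-1}$. The pointwise inner product of $\Theta_X$ with $\bar\sigma$ is a nonzero constant times $|R|^2$; see \cite{HS}.

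\begin{definition}[Admissible orbifolds]
A hyperk\"ahler orbifold $X$ is \emph{admissible} if $[\Theta_X] = \lambda[\bar\sigma]$ in $H^2(X,\OO)$ for some $\lambda \neq 0$. In particular, a point is admissible.
\end{definition}

A symplectic orbifold that is not flat is admissible, because $H^2(X,\OO)$ is spanned by the harmonic form $\bar\sigma$, and $\Theta_X$ is not $L^2$-orthogonal to it. We work with the larger class because the induction in \S\ref{SectionBounded} stays inside it.

\subsection{Sectors}

Let $X$ be a hyperk\"ahler orbifold of dimension $2n$. Its bundle $P$ of quaternionic orthonormal frames is a compact manifold. We have $X = P/\Sp(n)$, and the stabilizers of the action are the local groups.

\paragraph{Definition of sectors.} A \emph{sector} is a pair $(h,Q)$, taken up to conjugation, where $h \in \Sp(n)$ and $Q$ is a component of the fixed set $P^h$. The centralizer $Z(h)$ is connected, and $F = Q/Z(h)$ is a possibly ineffective orbifold. In a chart of $X$, it is the fixed locus of an element of the local group. Hence $F$ is hyperk\"ahler, say of dimension $2k$, and $F \to X$ is a totally geodesic immersion. Over $F$, we have the parallel decomposition
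\begin{equation*}
 E \defeq T^{1,0}X|_F = \bigoplus_{-\pi<\theta\leq\pi} E_\theta ,
\end{equation*}
where $h$ acts on $E_\theta$ by $e^{i\theta}$. Here $E_0 = T^{1,0}F$, the other summands make up the normal bundle $N$, and $\sigma$ pairs $E_\theta$ with $E_{-\theta}$, angles being read modulo $2\pi$. We write $m_Q$ for the order of the generic stabilizer of $Z(h)$ on $Q$, and $\int_F$ for the integral over the underlying effective orbifold.

\paragraph{Kawasaki's formula.} Put $\bfR = \frac{i}{2\pi}R$, viewed as a two-form on $F$ with values in Hermitian endomorphisms of $E$. It preserves each $E_\theta$. The \emph{mass} of the sector is
\begin{equation} \label{DefMass}
 \mass(h,Q) \defeq \frac{1}{m_Q}\int_F \frac{\td(F)}{\det_N(1-h^{-1}e^{-\bfR})} .
\end{equation}
The sector with $h=1$ has mass $\int_X \td(X)$. Kawasaki's theorem \cite{Kaw} states that
\begin{equation} \label{Kawasaki}
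 \chi(X,\OO) = \sum_{(h,Q)} \mass(h,Q).
\end{equation}

\begin{lemma} \label{LemmaArithmetic}
Suppose that all local groups of $X$ have order at most $L$. Then each mass is an algebraic number of degree at most $L$, and its conjugates are again masses. Moreover, there is a computable positive integer $D = D(n,L)$ such that $D\,\mass(h,Q)$ is an algebraic integer.
\end{lemma}

\begin{proof}
The Chern classes of the $E_\theta$ lie in the integral cohomology of the Borel construction $Q\times_{Z(h)} EZ(h)$. Consider its projection to the space underlying $F$. The stalks of the higher direct images of $\Z$ are higher cohomology groups of groups of order at most $L$, so they are killed by $L!$. By the Leray spectral sequence, $(L!)^{4k}$ times any class of degree $4k$ comes from an integral class on the underlying space. All Chern numbers of the bundles $E_\theta$, mixed ones included, therefore lie in $(L!)^{-4k}\Z$.

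Let $d\leq L$ be the order of $h$. The integrand of \eqref{DefMass} is a combination of Chern monomials. Its coefficients are universal rational polynomials in the numbers $(1-e^{-i\theta})^{-1}$, and these numbers become algebraic integers when multiplied by $d$. As $m_Q \leq L$, this gives $D$. Finally, raising $d$-th roots of unity to a power $t$ prime to $d$ sends $\mass(h,Q)$ to $\mass(h^t,Q)$.
\end{proof}

\section{The mass of a sector} \label{SectionMass}

Throughout this section, $(h,Q)$ is a sector of a hyperk\"ahler orbifold $X$, with $F$ of dimension $2k$. We write its mass as an integral over Brownian loops and show that it is positive when $X$ is admissible. We then derive an identity for the curvature of $N$.

\subsection{The localized path integral}

Fix a point in a chart of $F$. Let $v_{\theta,m}$ be independent standard complex Gaussian vectors in the fibers of the $E_\theta$, indexed by the $m\in\Z$ with $\theta+2\pi m\neq0$. Define a random real two-form on the tangent space of $F$ by
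\begin{equation} \label{DefEta}
 \eta \defeq \lim_{M\to\infty}\ \sum_\theta\sum_{|m|\leq M} \frac{\langle \bfR\, v_{\theta,m}, v_{\theta,m}\rangle}{\theta+2\pi m}.
\end{equation}
The means of the partial sums converge because the range of $m$ is symmetric. The centered terms are independent, with square summable coefficients, so the limit exists in every $L^q$ with $q<\infty$.

\begin{remark}
The $v_{\theta,m}$ are the Fourier coefficients of the velocity of a Brownian loop $b$ in $E$ with the twisted boundary condition $b_1 = hb_0$. In these terms, $\eta$ is the Stratonovich integral $i\int_0^1\langle \bfR\, b_t, *\dd b_t\rangle$. By the pair symmetry of $R$, it is proportional to the infinitesimal holonomy of $b$ in the directions tangent to $F$. The integrand in \eqref{GaussianFormula} below is thus the short time form of \eqref{Positivity}.
\end{remark}

\begin{proposition}[Positivity] \label{PropGaussian}
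We have
\begin{equation} \label{GaussianFormula}
 \mass(h,Q) = \frac{1}{m_Q\det_N(1-h)}\int_F \E\left[\frac{(-1)^k\,\eta^{2k}}{(2k)!}\right] \ \geq\ 0 .
\end{equation}
If the mass is zero, then all Chern numbers of the bundles $E_\theta$, mixed ones included, vanish.
\end{proposition}

\begin{proof}
For $\theta\neq0$, the product formula for the sine gives
\begin{equation*}
 \frac{1-e^{-i\theta-x}}{1-e^{-i\theta}} = e^{-x/2}\prod_{m\in\Z}\Bigl(1-\frac{ix}{\theta+2\pi m}\Bigr), \qquad
 \frac{1-e^{-x}}{x} = e^{-x/2}\prod_{m\neq0}\Bigl(1-\frac{ix}{2\pi m}\Bigr),
\end{equation*}
with symmetric partial products. Substitute $\bfR|_{E_\theta}$ for $x$, take determinants and multiply over all $\theta$. The exponential factors drop out since $\tr\bfR=0$. For a standard Gaussian vector $v$ in $E_\theta$ and a real number $c$, we have
\begin{equation*}
 \E\bigl[e^{ic\langle\bfR v,v\rangle}\bigr] = \det{}_{E_\theta}(1-ic\bfR)^{-1}.
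\end{equation*}
This is an identity of power series in the matrix entries, so it applies to matrices of two-forms. The integrand of \eqref{DefMass} therefore equals $\det_N(1-h^{-1})^{-1}\,\E[e^{i\eta}]$. The eigenvalues of $h$ on $N$ come in conjugate pairs, so $\det_N(1-h^{-1}) = \det_N(1-h)>0$. Taking the top degree part gives the equality in \eqref{GaussianFormula}.

By \eqref{Invariance}, $\eta$ is a real $(1,1)$-form invariant under $J$. The Hermitian form $v \mapsto -i\eta(v,\bar v)$ on $E_0$ hence changes sign under the antiunitary map $v\mapsto J\bar v$. Its eigenvalues are thus of the form $\pm y_1,\dots,\pm y_k$, and
\begin{equation*}
 \frac{(-1)^k\,\eta^{2k}}{(2k)!} = y_1^2\cdots y_k^2\ \mathrm{vol}_F \geq 0 .
\end{equation*}

Suppose now that the mass is zero. Then $\eta^{2k}=0$ almost surely at every point. Let $V$ be the space of two-forms $\sum_\theta\tr_{E_\theta}(\bfR S_\theta)$, with $S_\theta$ Hermitian; it contains all values of $\eta$. The sum of the terms with $1\leq m\leq 2n$ in \eqref{DefEta} has in its support all such forms with $S_\theta\geq0$, a set with nonempty interior in $V$. The remaining terms are independent of these, so the support of $\eta$ has nonempty interior as well. It follows that $\xi^{2k}=0$ for all $\xi\in V$. By polarization, any product of $2k$ elements of $V\otimes\C$ vanishes. The entries of $\bfR$ lie in $V\otimes\C$, so all Chern monomials of top degree vanish pointwise.
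\end{proof}

\subsection{Strict positivity}

\begin{theorem} \label{ThmStrict}
If $X$ is admissible, then every sector has positive mass.
\end{theorem}

This rests on the next lemma, whose case $h=1$ is due to Hitchin and Sawon \cite{HS}; for orbifolds, see \cite{FM, BS}.

\begin{lemma} \label{LemmaWheels}
The number $\int_F\Theta_X^k\wedge\sigma^k$ is a linear combination of Chern numbers of the bundles $E_\theta$, mixed ones included.
\end{lemma}

\begin{proof}
We use the Lie algebra calculus of Rozansky--Witten theory \cite{Kap, RW}. Consider the symmetric monoidal category of graded holomorphic bundles in which the morphisms are Dolbeault cohomology classes. In it, $T^{1,0}X[-1]$ is a Lie algebra. Its bracket is the Atiyah class, represented by $R$, and $\sigma$ is an invariant inner product. The Jacobi identity comes from a local formula, which expresses the Jacobiator as $\bar\partial$ of a covariant derivative of $R$, so it is valid on orbifolds.

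Pulling back to $F$, we obtain a metric Lie algebra $\mathfrak g = E[-1]$ with an automorphism $h$, whose fixed subalgebra is $\mathfrak k=E_0[-1]$. A homogeneous polynomial of degree $\ell$ in $x\in\mathfrak k$ is a class in $H^*(F,\Omega_F^\ell)$, and the Laplacian $\Delta$ of $\mathfrak k$ is contraction with $(\sigma|_F)^{-1}$. The polynomial $\tr_{E_\theta}(\ad x)^\ell$ is a constant multiple of $\mathrm{ch}_\ell(E_\theta)$. We write the following computation as for an ordinary metric Lie algebra, with $e_a\otimes e^a$ the inverse of the inner product. It uses only contractions, invariance and the Jacobi identity, so it holds in our category.

Put $\varepsilon_0=1$ and $\varepsilon_\theta=0$ for $\theta\neq0$. Define power series
\begin{equation*}
 f_\theta(z) = \frac12\coth\frac{z+i\theta}{2}-\frac{\varepsilon_\theta}{z}, \qquad \psi_\theta(z)=\int_0^z f_\theta, \qquad
 \mathcal J(x) = \exp\Bigl(\frac12\sum_\theta \tr_{E_\theta}\psi_\theta(\ad x)\Bigr).
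\end{equation*}
Let $f$ be the operator on $\mathfrak g$ given by $f_\theta(\ad x)$ on $E_\theta$. It is skew-adjoint, because $f_{-\theta}(z)=-f_\theta(-z)$. Let $\gamma = \langle[\cdot,\cdot],\cdot\rangle$. For a family $\Phi$ of power series in $z_1,z_2,z_3$, indexed by triples $(\theta_1,\theta_2,\theta_3)$, set
\begin{equation*}
 \vartheta[\Phi] \defeq \gamma(e_a\otimes e_b\otimes e_c)\ \gamma\bigl(\Phi\cdot(e^a\otimes e^b\otimes e^c)\bigr),
\end{equation*}
where $z_j$ acts as $\ad x$ on the $j$-th factor. This expression does not change when the three slots of $\Phi$ are permuted. By invariance of $\gamma$, it depends only on the restriction of $\Phi$ to $z_1+z_2+z_3=0$ and $\theta_1+\theta_2+\theta_3\in2\pi\Z$. Moreover, $\vartheta[1]$ is a nonzero constant multiple of $[\Theta_X|_F]$.

Abbreviate $f_j=f_{\theta_j}(z_j)$ and $\varepsilon_j = \varepsilon_{\theta_j}$. For $y\in\mathfrak k$, we have
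\begin{equation*}
 \partial_y\log\mathcal J=\tfrac12\tr(f\ad y)=\tfrac12\langle y,\rho\rangle, \qquad \text{where}\quad \rho=[fe_a,e^a]\in\mathfrak k.
\end{equation*}
The Jacobi identity and the skew-adjointness of $f$ give
\begin{equation*}
 \langle\rho,\rho\rangle = \langle[fe_a,fe_b],[e^a,e^b]\rangle-\langle[fe_a,e^b],[e^a,fe_b]\rangle = 2\,\vartheta[f_1f_2].
\end{equation*}
The derivative of $f$ is a divided difference: $\langle(\partial_yf)u,w\rangle$ is the value of $\gamma(y\otimes\,\cdot\,)$ on $\frac{f_1+f_2}{z_1+z_2}\cdot(u\otimes w)$. Hence
\begin{equation*}
 \Delta\log\mathcal J = -\frac12\,\vartheta\Bigl[\varepsilon_3\frac{f_1+f_2}{z_1+z_2}\Bigr], \qquad
 \frac{\Delta\mathcal J}{\mathcal J} = \frac16\,\vartheta\Bigl[\sum_{\mathrm{cyclic}}\Bigl(f_1f_2+\varepsilon_3\frac{f_1+f_2}{z_3}\Bigr)\Bigr].
\end{equation*}
On the relevant triples, either all three $\varepsilon_j$ equal one or at most one does. In both cases $\sum_{\mathrm{cyclic}}\varepsilon_1\varepsilon_2/(z_1z_2)=0$. The sum in brackets is therefore
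\begin{equation*}
 \frac14\sum_{\mathrm{cyclic}}\coth\frac{z_1+i\theta_1}{2}\,\coth\frac{z_2+i\theta_2}{2} = -\frac14 ,
\end{equation*}
by the addition formula. So $\Delta\mathcal J=-\frac1{24}\vartheta[1]\mathcal J$, and $(\Delta^k\mathcal J)(0)=(-\vartheta[1]/24)^k$. The left side of the last equation is the contraction of the degree $2k$ part of $\mathcal J$ with $(\sigma|_F)^{-k}$, and that part is a polynomial in the Chern classes of the $E_\theta$. Multiply by $\sigma^k$ and integrate.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmStrict}]
By admissibility, $\int_F\Theta_X^k\wedge\sigma^k=\lambda^k\int_F\bar\sigma^k\wedge\sigma^k\neq0$. Some Chern number is then nonzero by Lemma~\ref{LemmaWheels}, and Prop.~\ref{PropGaussian} applies.
\end{proof}

\subsection{A curvature identity}

Choose a unitary basis $(e_a)$ of a fiber of $E$ such that $e_a\in E_{\theta_a}$ and $J\bar e_a=\pm e_{a^*}$ for an involution $a\mapsto a^*$. The indices $u,v$ always refer to $E_0$. Put $c_a=\cot(\theta_a/2)$ if $e_a$ is normal and $c_a=0$ otherwise, so that $c_{a^*}=-c_a$. For $\theta\neq0$, define
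\begin{equation*}
 \tau^\theta_{u\bar v} = \sum_{\theta_a=\theta}R_{u\bar va\bar a}, \qquad
 B_\theta = \int_F\sum_{u,v}\sum_{\theta_a=\theta_b=\theta}|R_{u\bar va\bar b}|^2, \qquad
 \Lambda = \frac23\int_F\sum_u\sum_{a,b,c\ \mathrm{normal}}|\Omega_{uabc}|^2 .
\end{equation*}
Thus $B_\theta$ is the squared $L^2$-norm of the curvature of $E_\theta$, and $\tau^\theta$ is the trace of this curvature. We have $B_{-\theta}=B_\theta$ and $\|\tau^\theta\|^2_{L^2}\leq \operatorname{rk}(E_\theta)B_\theta$.

\begin{proposition} \label{PropIdentity}
For every sector,
\begin{equation} \label{Identity}
 \Bigl\|\sum_{\theta\neq0}\cot(\theta/2)\,\tau^\theta\Bigr\|_{L^2}^2+2\sum_{\theta\neq0}\cot^2(\theta/2)\,B_\theta=\Lambda .
\end{equation}
\end{proposition}

What matters for us is that $\Lambda$ does not involve the angles. This lets us compare different group elements with the same fixed locus.

\begin{proof}
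The endomorphism $\operatorname{diag}(c_a)$ of $E$ is parallel, so $\phi=\sum c_ac_bR_{a\bar ab\bar b}$ is a well-defined function on $F$. As $F$ is totally geodesic, the Laplacian of $\phi$ is a multiple of $\sum c_ac_b\nabla_u\nabla_{\bar u}R_{a\bar ab\bar b}$. By the second Bianchi identity,
\begin{equation*}
 \nabla_u\nabla_{\bar u}R_{a\bar ab\bar b} = \nabla_u\nabla_{\bar a}R_{a\bar ub\bar b} = \nabla_{\bar a}\nabla_aR_{u\bar ub\bar b}+[\nabla_u,\nabla_{\bar a}]R_{a\bar ub\bar b},
\end{equation*}
and the Ricci identity gives
\begin{equation*}
 [\nabla_u,\nabla_{\bar a}]R_{a\bar ub\bar b} = \sum_e\Bigl(-R_{u\bar ea\bar a}R_{e\bar ub\bar b}+R_{u\bar ue\bar a}R_{a\bar eb\bar b}-|R_{u\bar ab\bar e}|^2+|R_{u\bar ae\bar b}|^2\Bigr).
\end{equation*}
By \eqref{PartialTrace}, the terms $\nabla_{\bar a}\nabla_aR_{u\bar ub\bar b}$ and $R_{u\bar ue\bar a}R_{a\bar eb\bar b}$ disappear when we sum over $u$.

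Let $\mu_{abe}=\sum_u|\Omega_{uabe}|^2$. It is symmetric, and by $h$-invariance it vanishes unless $\theta_a+\theta_b+\theta_e\in2\pi\Z$. Likewise, $R_{u\bar ea\bar a}=0$ unless $e$ is a tangent index. We have $\sum_u|R_{u\bar ab\bar e}|^2=\mu_{a^*be^*}$. Since $c_{a^*}=-c_a$, each of the last two terms above contributes $\sum c_ac_b\,\mu_{abe}$ after multiplication by $c_ac_b$ and summation. Integrating over $F$ and symmetrizing, we find
\begin{equation*}
 \Bigl\|\sum_{\theta\neq0}\cot(\theta/2)\,\tau^\theta\Bigr\|_{L^2}^2 = \frac23\int_F\sum_{a,b,e}(c_ac_b+c_bc_e+c_ec_a)\,\mu_{abe}.
\end{equation*}
Consider a triple with $\mu_{abe}\neq0$. If all three indices are normal, the bracket equals $1$ by the addition formula for the cotangent, and these triples contribute $\Lambda$. If exactly one index is tangent, the other two angles are $\pm\theta$ and the bracket equals $-\cot^2(\theta/2)$. The tangent index can be in any of three places, so these triples contribute $-2\sum_\theta\cot^2(\theta/2)B_\theta$. In the remaining case, all indices are tangent and the bracket is zero.
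\end{proof}

\section{Boundedness of singularities} \label{SectionBounded}

We now combine the results of \S\ref{SectionMass} to prove the main theorem.

\begin{theorem} \label{ThmMain}
For every $n$, there is a computable constant $C_n$ with the following property. If $X$ is a symplectic orbifold of dimension $2n$, then all local groups of $X$ have order at most $C_n$, and the singular locus of $X$ has at most $C_n$ irreducible components.
\end{theorem}

The statement that lends itself to induction is the following.

\begin{proposition} \label{PropInduction}
There are computable constants $L_n$ and $0<\delta_n\leq1$ such that in every admissible orbifold of dimension at most $2n$, all local groups have order at most $L_n$ and all sectors have mass at least $\delta_n$.
\end{proposition}

\begin{proof}
For $n=0$, take $L_0=\delta_0=1$. Let $X$ be admissible of dimension $2n>0$, and assume the claim for $n-1$. By Jordan's theorem, there is a computable $j_n$ such that every finite subgroup of $\Sp(n)$ has an abelian subgroup of index at most $j_n$. Put
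\begin{equation*}
 \nu=n^2+n, \qquad M=160\,\nu\,32^n\,n!\,j_n/\delta_{n-1}.
\end{equation*}
Let $\Gamma$ be a local group of $X$. In Steps 1--4, we show that $|\Gamma|\leq j_nM^{2^\nu}$.

\medskip

\emph{Step 1: A subgroup without characters of small order.} Let $A_0\subset\Gamma$ be abelian of index at most $j_n$. Realize $\Gamma$ as the stabilizer of a frame $\mathsf u\in P$ in which $A_0$ is diagonal, acting on $\C^{2n}$ by characters $\chi_1^{\pm1},\dots,\chi_n^{\pm1}$. Let $\mathcal C$ be the list of the $\nu$ characters
\begin{equation*}
 \chi_a, \qquad \chi_a\chi_b\quad(a\leq b), \qquad \chi_a\chi_b^{-1}\quad(a<b).
\end{equation*}
If some member of $\mathcal C$ restricts to a nontrivial character of $A_s$ of order less than $M[A_0:A_s]$, let $A_{s+1}\subset A_s$ be its kernel. Then $[A_0:A_{s+1}]\leq M[A_0:A_s]^2$. The process stops after at most $\nu$ steps, at a subgroup $A$ with $[A_0:A]\leq M^{2^\nu}$. On $A$, each member of $\mathcal C$ is either trivial or has order at least
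\begin{equation*}
 d \defeq M[A_0:A].
\end{equation*}
If $A$ is trivial, the bound on $|\Gamma|$ follows. We assume that it is not and derive a contradiction.

\medskip

\emph{Step 2: Regular elements.} Call $g\in A$ \emph{regular} if $\chi(g)\neq1$ for every $\chi\in\mathcal C$ that is nontrivial on $A$. The proportion of non-regular elements is at most $\nu/d$. Put $\epsilon=4\pi\nu/d$, and note that $\epsilon\leq1/(5n^2)$. For a character $\chi$ of order at least $d$ and $0<t<\pi$, the proportion of $g\in A$ with $|\arg\chi(g)|\leq t$ lies between $t/2\pi$ and $t/\pi+1/d$. This has two consequences.
\begin{enumerate}
\item[(i)] If $\chi_a$ is nontrivial on $A$, then at least $\nu|A|/d$ regular elements satisfy $|\arg\chi_a(g)|\leq\epsilon$.
\item[(ii)] Some regular element satisfies $|\arg\chi_a(g)|>1/n$ for all $\chi_a$ that are nontrivial on $A$. Indeed, the proportion of excluded elements is at most $1/\pi+(n+\nu)/d<1$.
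\end{enumerate}

Let $Q$ be the component of $P^A$ through $\mathsf u$. As a representation of $A$, the space $T_{\mathsf u}P$ is $\C^{2n}\oplus\mathfrak{sp}(n)$, and its nontrivial characters are members of $\mathcal C$ or their inverses. A regular $g$ thus has the same fixed vectors in $T_{\mathsf u}P$ as $A$, so $Q$ is also a component of $P^g$. It also has the same eigenspaces in $\C^{2n}$ as $A$, hence the same centralizer. All sectors $(g,Q)$ with $g$ regular therefore share the orbifold $F$, the integer $m_Q\leq|\Gamma|$, the number $\Lambda$ and the decomposition $N=\bigoplus N_\chi$ by characters of $A$. Since $A$ is nontrivial, $\dim F<2n$.

\medskip

\emph{Step 3: The normal bundle is flat.} Let $B_\chi$ be the squared $L^2$-norm of the curvature of $N_\chi$. Apply \eqref{Identity} to an element as in (i). Since $|\cot(\theta/2)|\geq1/\epsilon$ for $0<|\theta|\leq\epsilon$, we get $2B_\chi\leq\epsilon^2\Lambda$ for each of the at most $2n$ characters $\chi$. Next apply \eqref{Identity} to an element as in (ii). All cotangents are then at most $2n$ in absolute value, and the Cauchy--Schwarz inequality gives
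\begin{equation*}
 \Lambda \leq 4n^2(2n+2)\sum_\chi B_\chi \leq 16n^4\epsilon^2\Lambda \leq \tfrac{16}{25}\Lambda .
\end{equation*}
Hence $\Lambda=0$, and all $B_\chi$ vanish. In particular, $N$ is flat.

It also follows that, along $F$, a component $\Omega_{uabc}$ vanishes as soon as one of $a,b,c$ is normal. For three normal indices this is $\Lambda=0$, for two it is $B_\chi=0$, and for one it follows from $A$-invariance. Consequently $\Theta_X|_F=\Theta_F$, and the effective orbifold underlying $F$ is admissible. The induction hypothesis now gives $\int_F\td(F)\geq\delta_{n-1}$.

\medskip

\emph{Step 4: Too much mass.} Fix one $\chi_a$ that is nontrivial on $A$, and let $g$ be as in (i). As $N$ is flat,
\begin{equation*}
 \mass(g,Q)=\frac{\int_F\td(F)}{m_Q\det_N(1-g)} \geq \frac{\delta_{n-1}}{|\Gamma|\,4^{n-1}\epsilon^2}.
\end{equation*}
A conjugacy class of $\Sp(n)$ contains at most $2^nn!$ diagonal elements, so these $g$ give at least $\nu|A|/(d\,2^nn!)$ distinct sectors. All other sectors have nonnegative mass by Prop.~\ref{PropGaussian}. Using \eqref{TotalBound}, \eqref{Kawasaki} and $|\Gamma|\leq j_nd|A|/M$, we obtain
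\begin{equation*}
 4^n \ \geq\ \frac{\nu|A|}{d\,2^nn!}\cdot\frac{\delta_{n-1}M}{j_nd|A|\,4^{n-1}}\cdot\frac{d^2}{16\pi^2\nu^2}
 \ =\ \frac{160\cdot32^n}{16\pi^2\,2^n\,4^{n-1}} \ >\ 4^n .
\end{equation*}
This is the desired contradiction. We let $L_n$ be an integer at least as large as $L_{n-1}$ and $j_nM^{2^\nu}$.

\medskip

\emph{Step 5: The lower bound for masses.} Let $\mass$ be the mass of a sector of $X$, and let $D=D(n,L_n)$ be as in Lemma~\ref{LemmaArithmetic}. By Thm.~\ref{ThmStrict}, $D\mass$ is a nonzero algebraic integer, so its norm is at least one in absolute value. It has at most $L_n$ conjugates. They all lie in $(0,4^nD]$, by Prop.~\ref{PropGaussian}, \eqref{TotalBound} and \eqref{Kawasaki}. Hence $\mass\geq(4^nD)^{-L_n}$, and we let $\delta_n$ be the smaller of this number and $\delta_{n-1}$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmMain}]
If $X$ is not flat, it is admissible. Its local groups then have order at most $L_n$, and by \eqref{TotalBound} and \eqref{Kawasaki} it has at most $4^n/\delta_n$ sectors. The singular locus is the union of the images of the sectors with $h\neq1$. These images are irreducible analytic sets, so their number bounds the number of components.

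If $X$ is flat, it is the quotient of $\mathbb R^{4n}$ by a crystallographic group. By Bieberbach's theorems, there are finitely many such groups up to affine equivalence, and Zassenhaus' algorithm lists them.
\end{proof}

\section{Symplectic automorphisms} \label{SectionAutomorphisms}

In this last section, we apply the preceding results to finite groups of automorphisms. The first bound follows the pattern of Hurwitz's theorem for curves, with the Todd number in the role of the Euler characteristic.

\begin{theorem} \label{ThmGroups}
Let $X$ be a symplectic orbifold of dimension $2n$ that is not flat, for instance an irreducible symplectic manifold. Every finite group $G$ of automorphisms of $X$ preserving $\sigma$ has order at most $4^n/\delta_n$.
\end{theorem}

\begin{proof}
The Ricci-flat metric in a $G$-invariant K\"ahler class is $G$-invariant. So $X/G$ is a symplectic orbifold that is not flat, and hence it is admissible. By Prop.~\ref{PropInduction} for $X/G$ and Prop.~\ref{PropGaussian} for $X$,
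\begin{equation*}
 \delta_n\leq\int_{X/G}\td(X/G)=\frac1{|G|}\int_X\td(X)\leq\frac{\chi(X,\OO)}{|G|}\leq\frac{4^n}{|G|}. \qedhere
\end{equation*}
\end{proof}

\paragraph{Automorphisms of prime order.} For primes, the argument of \S\ref{SectionBounded} can be made almost sharp.

\begin{theorem} \label{ThmPrime}
Let $X$ be an irreducible symplectic manifold of dimension $2n$, and let $g$ be an automorphism of prime order $p$ preserving $\sigma$. Then $p\leq300\,(n+1)\log^2(n+1)$.
\end{theorem}

For the rest of the section, we put $\ell=\log(n+1)$ and $\zeta=e^{2\pi i/p}$, and we assume that $p>300(n+1)\ell^2$. Since $\log\bigl(300(n+1)\ell^2\bigr)\leq10\,\ell$, this implies
\begin{equation} \label{LargeP}
 p>288, \qquad p>30\,(n+1)\,\ell\log p .
\end{equation}
The arithmetic part of the proof is the following lemma.

\begin{lemma} \label{LemmaProducts}
Let $1\leq r\leq n$, and let $k_1,\dots,k_r$ be prime to $p$. Then there is $t$ prime to $p$ with $\prod_j|1-\zeta^{tk_j}|^{-2}>n+1$.
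\end{lemma}

\begin{proof}
Suppose not. Then $f(t)=-\sum_j\log|1-\zeta^{tk_j}|^2$ satisfies $f(t)\leq\ell$ for all nonzero $t\in\Z/p$. We first show that $r$ must be small.

Let $z\neq1$ be a $p$-th root of unity. In the series $-\log|1-z|^2=\sum_{m \geq 1}(z^m+z^{-m})/m$, group the terms in blocks of length $p$ and use $\sum_{x=1}^pz^x=0$. This gives
\begin{equation*}
 -\log|1-z|^2=\sum_{x=1}^{p-1}w(x)(z^x+z^{-x}), \qquad w(x)=\sum_{q\geq0}\Bigl(\frac1{x+qp}-\frac1{(q+1)p}\Bigr)\geq0,
\end{equation*}
with $w(1)\geq1-1/p$. Let $s(x)$ be the number of $j$ with $k_j\equiv\pm x \pmod p$. We conclude that $f(t)=\sum_xW(x)\zeta^{xt}$ for $t\neq0$, where $W(0)=0$ and $W\geq(1-1/p)s$. Define $f(0)$ by the same formula. Then $f$ has mean zero, and $\prod_{t\neq0}|1-\zeta^t|=p$ gives $f(0)=2r\log p$.

Put $\kappa=f(0)/p$, so that $\kappa<1/(15\ell)<0.1$ by \eqref{LargeP}. Put also
\begin{equation*}
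 S(t)=\sum_xs(x)\zeta^{xt}, \qquad U=\sum_xs(x)^2\geq2r, \qquad \varphi=\ell-f+f(0)\mathbf 1_{\{0\}}\geq0 ,
\end{equation*}
and let $\E$ denote the average over $\Z/p$. We have $\E[fS]\geq(1-1/p)U$ and $\E[fS^2]\geq0$, because all Fourier coefficients involved are nonnegative. With $S(0)=2r\leq U$, this yields
\begin{equation*}
 \E[\varphi]=\ell+\kappa, \qquad \E[\varphi S]\leq-(1-1/p-\kappa)U, \qquad \E[\varphi S^2]\leq\ell U+\kappa U^2 .
\end{equation*}
The Cauchy--Schwarz inequality for the weight $\varphi$ now gives
\begin{equation*}
 0.79\leq(1-1/p-\kappa)^2\leq(\ell+\kappa)(\kappa+\ell/U)\leq0.08+1.15\,\ell^2/U .
\end{equation*}
Hence $r\leq U/2\leq\ell^2\leq\sqrt p/2$.

Next, let $\beta=\prod_j(1-\zeta^{k_j})^{-1}$ and $y(x)=\frac1p\Tr(\zeta^x\beta)$, where $\Tr$ is the trace of $\Q(\zeta)/\Q$. By Parseval's identity,
\begin{equation} \label{Parseval}
 \sum_{x\in\Z/p}y(x)^2=\frac1p\sum_{t\neq0}e^{f(t)}\leq n+1 .
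\end{equation}
Write $\varpi=\zeta-1$, so that $\beta=\alpha\varpi^{-r}$ for a unit $\alpha$. The different of $\Z[\zeta]$ is generated by $\varpi^{p-2}$, so $\Tr(\alpha\varpi^i)$ is an integer for $i\geq-r$. It is divisible by $p$ for $i\geq1$, and not for $i=0$. Expanding $\zeta^x=\sum_i\binom xi\varpi^i$, we see that $p\,y(x)$ is an integer, congruent modulo $p$ to a polynomial in $x$ of degree exactly $r$. Weil's bound \cite{Weil} gives $|\sum_xe^{2\pi iy(x)}|\leq(r-1)\sqrt p\leq p/2$. Therefore
\begin{equation*}
 \sum_xy(x)^2\geq\frac1{2\pi^2}\sum_x\bigl(1-\cos2\pi y(x)\bigr)\geq\frac p{4\pi^2}>n+1,
\end{equation*}
which contradicts \eqref{Parseval}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmPrime}]
Choose a $g$-invariant hyperk\"ahler metric. The twisted sectors of $X/\langle g\rangle$ are given by a component $F$ of the fixed set together with a power $g^t$, $t\neq0$. Fix $F$. Let $r_j$ be the rank of the subbundle of $N$ on which $g$ acts by $\zeta^j$, and let $B_j$ be the squared $L^2$-norm of its curvature. Then $\sum r_j\leq2n$ and $B_j=B_{-j}$.

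Apply \eqref{Identity} to $g^t$ with $tj\equiv1$. This gives $4\cot^2(\pi/p)B_j\leq\Lambda$. For arbitrary $t\neq0$, the same identity and the triangle inequality give
\begin{equation*}
 \sqrt\Lambda\leq\sum_j\bigl|\cot(\pi tj/p)\bigr|\,(\sqrt{r_j}+\sqrt2)\sqrt{B_j}
 \leq\frac{1+\sqrt2}{2}\tan(\pi/p)\sqrt\Lambda\,\sum_jr_j\bigl|\cot(\pi tj/p)\bigr| .
\end{equation*}
The average of $|\cot(\pi t/p)|$ over $t\neq0$ is at most $\frac{2p\log p}{\pi(p-1)}$. Averaging over $t$ and using $p>288$, we get $\sqrt\Lambda\leq\frac{5n\log p}{p}\sqrt\Lambda$. By \eqref{LargeP}, it follows that $\Lambda=0$, so every component $F$ has flat normal bundle.

The cohomology $H^*(X,\OO)$ has the basis $1,\bar\sigma,\dots,\bar\sigma^n$, on which $g$ acts trivially. The holomorphic Lefschetz formula \cite{AS} thus reads
\begin{equation*}
 n+1=\sum_F\frac{\chi(F,\OO)}{\det_N(1-g^t)} \qquad\text{for all } t\neq0 .
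\end{equation*}
All terms are nonnegative by Prop.~\ref{PropGaussian}, so there is a component with $\chi(F,\OO)\geq1$. Let $\zeta^{\pm k_1},\dots,\zeta^{\pm k_r}$ be the eigenvalues of $g$ on its normal bundle; here $r\geq1$ since $g\neq1$. Then $\prod_j|1-\zeta^{tk_j}|^{-2}\leq n+1$ for all $t\neq0$, contradicting Lemma~\ref{LemmaProducts}.
\end{proof}

\end{document}
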